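\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\noi}{\noindent}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\eop}{\hfill$\square$\bigskip}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\Gd}{\check G}
\newcommand{\gd}{\check{\mathfrak g}}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\RHom}{{\rm RHom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Fr}{{\rm Fr}}
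\newcommand{\Pf}{{\rm Pf}}
\newcommand{\Op}{{\rm Op}}

\title{Galois periods of unramified cusp forms\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split simple adjoint group of any type and $E/F$ a quadratic
extension of function fields, ramified or not. Under mild conditions on the
genus and the characteristic, we prove the global form of Prasad's conjecture on
distinction for the unramified cusp forms of $G$ over $E$ with stable Langlands
parameter. We decide when the period over $G(\mathbb A_F)$ vanishes, and we
compute its absolute value in terms of adjoint $L$-functions.
\end{abstract}

\section*{Introduction}

Let $F$ be the function field of a smooth projective geometrically connected
curve $C$ of genus $g$ over a finite field $\Fq$ of characteristic $p$. Let
$E/F$ be a separable quadratic field extension, with quadratic character $\eta$,
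and let $G$ be a split simple group of adjoint type. The {\it Galois period} of
a cusp form $f$ on $G(E)\backslash G(\mathbb A_E)$ is
$$
\lambda(f)=\int_{G(F)\backslash G(\mathbb A_F)}f(h)\,dh .
$$
Here, and in the Petersson norm $\|f\|$, the standard maximal compact subgroup
has volume $1$.

The local counterpart of $\lambda$ is a $G(F_v)$-invariant linear form on a
representation of $G(E_v)$. Prasad [Pr] predicts that such forms are governed by
the ways of extending the Langlands parameter from $E_v$ to $F_v$. For the
Steinberg representation, Broussous and Court\`es [BC] obtained the form by
summing a function on the building over $E_v$ along the building over $F_v$.
Beuzart-Plessis [BP] later treated this representation for all $p$-adic groups.
For unramified $f$, the period $\lambda(f)$ is a sum of the same kind, with
stacks of $G$-bundles in place of buildings.

Fix $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\CC$. Let
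$\Gd$ be the dual group and $Z$ its center. Let $\vartheta$ be a Chevalley
involution of $\Gd$, by which we mean one that inverts a maximal torus. Put
$$
{}^LX=\Gd\rtimes\{1,\vartheta\},\qquad \{1,\vartheta\}={\rm Gal}(E/F).
$$
An {\it extension} of an everywhere unramified parameter $\sigma:W_E\to\Gd$ is a
homomorphism $\tilde\sigma:W_F\to{}^LX$ over ${\rm Gal}(E/F)$ that restricts to
$\sigma$. We call it {\it admissible} if, at each place ramified in $E$, the
image of inertia is generated by a conjugate of $\vartheta$. Let $\Ad$ be the
representation of ${}^LX$ on the Lie algebra $\gd$. In rough form, the
expectation is the following.
\bigskip

\noi{\bf Conjecture} (compare [Pr], [SV, \S17], [BZSV, \S14]). {\it Let $f$ be a
tempered cusp form with parameter $\sigma$.}
\smallskip

(a) {\it Subject to local conditions, $\lambda(f)\neq0$ if and only if $\sigma$
has an extension $\tilde\sigma$.}
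\smallskip

(b) {\it If $\tilde\sigma$ is unique up to $Z$, then $|\lambda(f)|^2/\|f\|^2$ is
an elementary multiple of
$L(1,\tilde\sigma,\Ad\otimes\eta)/L(1,\tilde\sigma,\Ad)$.}
\bigskip

Results of this kind are known, mostly over number fields, for groups of type
$A$. See Flicker [Fl] for ${\rm GL}(n)$, Anandavardhanan and Prasad [AP] for
${\rm SL}(2)$, and Jacquet [J] and Feigon, Lapid and Offen [FLO] for unitary
periods of ${\rm GL}(n)$. They rest on the Asai integral or on a relative trace
formula for ${\rm GL}(n)$.

Call $\sigma$ {\it stable} if the image of the geometric fundamental group lies
in no proper parabolic subgroup of $\Gd$ and has centralizer $Z$. This holds, for
instance, when that image is Zariski dense. Our main result covers every type of
group and every quadratic extension.
\bigskip

\noi{\bf Theorem 1.} {\it Suppose that}
\smallskip

(i) {\it $g\geq2$,}
\smallskip

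(ii) {\it $p$ is odd and satisfies the standing hypotheses of {\rm [GR]}, namely
those of {\rm [AGK, 14.4.1, D.1.1]} (for given $G$ they exclude finitely many
primes),}
\smallskip

(iii) {\it $f\ne0$ is an everywhere unramified cusp form on $G(\mathbb A_E)$
whose parameter $\sigma$, in the sense of V. Lafforgue {\rm [La2]}, is stable.}
\smallskip

\noi{\it Then $\lambda(f)\neq0$ if and only if $\sigma$ has an admissible
extension $\tilde\sigma$. In that case
$$
\frac{|\lambda(f)|^2}{\|f\|^2}=|Z|\;q^{-m\dim B}\;
\frac{L(1,\tilde\sigma,\Ad\otimes\eta)}{L(1,\tilde\sigma,\Ad)} ,
$$
where $2m$ is the degree of the discriminant of $E/F$, $B$ is a Borel subgroup
of $G$, and the $L$-functions are complete.}
\bigskip

For example, let $G$ be of type $G_2$, $F_4$ or $E_8$ and let $E/F$ be
unramified. Then $\lambda(f)\ne0$ exactly when $\sigma$ is the base change of a
parameter $W_F\to\Gd$.

The restrictions on $p$, apart from $p\neq2$, come from the results we quote.
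Condition (iii) and the adjointness of $G$ are used in an essential way. We prove
nothing about ramified forms, non-stable parameters or number fields.

Let $\pi:C'\to C$ be the double cover attached to $E$. The form $f$ is the trace
function of a Hecke eigensheaf on $\Bun_G(C')$. So $\lambda(f)$ is the trace of
Frobenius on the cohomology of the pullback of this sheaf along
$i=\pi^*:\Bun_G(C)\to\Bun_G(C')$. We compute this cohomology by lifting to
characteristic $0$, where the parameter moves in an algebraic family. There we
establish the following case, over the stable locus, of the duality between
period sheaves and $L$-sheaves proposed in [BZSV].
\bigskip

\noi{\bf Theorem 2.} {\it Let $\pi:C'\to C$ be a double cover of smooth
projective complex curves, with $C$ connected of genus at least $2$. Let
$Y^\gamma$ be a connected component of $\Bun_G(C)$. Over the stack of stable
$\Gd$-local systems on $C'$, the geometric Langlands transform of
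$i_!\CC_{Y^\gamma}$ is a shifted line bundle on the smooth closed substack of
local systems that have an admissible extension.}
\bigskip

The proof plays two estimates against each other. A microlocal argument bounds
the length of a free resolution of the transform. A symmetry of Hecke
correspondences bounds the codimension of its support from below. The two bounds
coincide, so the transform is a vector bundle on its support. Its rank is then
read off along the opers.

We use the geometric Langlands equivalence [GLC] and its specialization to
characteristic $p$ [GR]. The closest earlier work is that of Chen and Wang [CW]
on the Gross--Prasad period over $\CC$. They too prove a local freeness
statement, in their case with the Atiyah class, and then compute a rank on the
eigensheaves of [BD]. Periods over function fields are studied as traces on
cohomology in [LW]. The formula for $\|f\|^2$ that we recover in \S6 is a known
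consequence of geometric Langlands; it corresponds to the group case of [BZSV].
Other sources are credited where they are used.

\section{Notation: bundles and local systems}

We work over $k=\overline{\mathbb F}_q$ or over $\CC$, with coefficients in
$\Lambda=\overline{\mathbb Q}_\ell\simeq\CC$. Over $\CC$ we pass from
$\ell$-adic complexes to their Betti realizations, and then to regular holonomic
complexes; this preserves $\Ext$ groups. Functors on sheaves are derived, and
$\DD$ is Verdier duality.

Let $\pi:C'\to C$ be a double cover with involution $\tau$ and $2m$ branch
points, and let $C^\circ\subset C'$ be its \'etale locus. We allow
$C'=C\sqcup C$, which is what the extension $E=F\mathbb F_{q^2}$ becomes over
$k$. In that case the results quoted for $G$ on $C'$ are those for $G\times G$
on $C$. Write $\pi_*\cO=\cO\oplus L^{-1}$ and $D=\omega_C\otimes L$. Then
$$
\deg L=m,\qquad \omega_{C'}=\pi^*D,\qquad \pi_*\omega_{C'}=D\oplus\omega_C ,
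$$
and the trace map is the second projection.

We fix a $\tau$-equivariant square root $\kappa$ of $\pi^*D$. If $m$ is even,
take $\kappa=\pi^*D^{1/2}$. If $m$ is odd, choose a ramification point $y'$,
with image $y$, and take $\kappa=\pi^*(D(-y)^{1/2})(y')$.

Put $Y=\Bun_G(C)$ and $Y'=\Bun_G(C')$. Four integers will occur throughout:
$$
d=\dim Y=(g-1)\dim G,\qquad d'=\dim Y'=2d+m\dim G,
$$
$$
a=d+m\dim B,\qquad e=d+m\dim G/B .
$$
Note that $a+e=d'$. The morphism $i:Y\to Y'$ is affine, since $Y$ classifies
descent data. We set
$$
\cP_!=i_!\Lambda[d],\qquad \cP_*=i_*\Lambda[d].
$$
The components $Y^\gamma$ of $Y$ are indexed by the characters $\gamma$ of $Z$,
and $\cP_!^\gamma$, $\cP_*^\gamma$ are the corresponding summands. The neutral
components are $Y^0$ and $Y'^0$.

For a $\Gd$-local system $\sigma$ on $C'$ and a representation $W$ of $\Gd$, let
$W_\sigma$ be the associated local system. Put
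$\sigma^\dagger=\vartheta(\tau^*\sigma)$ and
$$
\Phi(\sigma)=\{\psi:\sigma\xrightarrow{\ \sim\ }\sigma^\dagger\ ;\
\psi^\dagger\psi=1\}.
$$
By descent, this is the set of extensions of $\sigma$ to an ${}^LX$-local system
on $\pi(C^\circ)$. If $\sigma$ comes from a parameter of $W_E$, the extensions to
$W_F$ are the fixed points of Frobenius on $\Phi(\sigma)$.

Let $\sigma$ be stable (on each component of $C'$). Since $\vartheta$ inverts
$Z$, the set $\Phi(\sigma)$ is empty or a $Z$-torsor. The cohomology of
$\gd_\sigma$ reduces to
$$
T=H^1(C',\gd_\sigma),\qquad \dim T=2d'.
$$
If $\Phi(\sigma)\neq\emptyset$, then $\tau$ acts on $T$, independently of the
choice of $\psi$. Let $T^+$ and $T^-$ be its eigenspaces.

Over $\CC$, let ${\rm LS}$ be the stack of de Rham $\Gd$-local systems on $C'$.
The stable ones are closed points of ${\rm LS}$. They form an open substack
$\cS$, which is a gerbe with finite abelian band over a smooth variety $S$ of
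dimension $2d'$.

\begin{lemma}\label{fixed}
The stable $\sigma$ with $\Phi(\sigma)\neq\emptyset$ form a smooth closed
substack $\cZ^{\rm all}$ of $\cS$. It is open and closed in the preimage of the
fixed scheme of $\dagger$ on $S$. Its codimension at $\sigma$ is at least $2e$,
with equality if and only if the extensions of $\sigma$ are admissible.
\end{lemma}

\pf The fixed scheme of an involution on a smooth variety is smooth. Above it,
${\rm Isom}(\sigma,\sigma^\dagger)$ is finite \'etale, and the condition
$\psi^\dagger\psi=1$ is open and closed. This gives the first two assertions.
The tangent space is $T^+$. By the Euler characteristic formula,
$$
\dim T^+=2d+\sum_y\dim(\gd/\gd^{\epsilon_y}),
$$
where $\epsilon_y\in\Gd\vartheta$ is the monodromy, of order $2$, at the branch
point $y$. By the Iwasawa decomposition each of the $2m$ terms is at most
$\dim B$. Equality holds exactly when $\epsilon_y$ inverts a maximal torus, that
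is, when it is conjugate to $z\vartheta$ for some $z\in Z$. Finally $z\vartheta$
is conjugate to $\vartheta$, because $t\vartheta t^{-1}=t^2\vartheta$ for $t$ in
a maximal torus inverted by $\vartheta$. \eop

We denote by $\cZ$ the admissible part of $\cZ^{\rm all}$. It has at most one
connected component, by Proposition \ref{conn} of the appendix.

\section{Hecke eigensheaves}

Let $H_W$ be the Hecke functor attached to $W$; it takes complexes on $Y'$ to
complexes on $Y'\times C'$. A constructible complex is {\it cuspidal} if, for
each proper parabolic subgroup $P=MU$, its cohomology with compact support
vanishes on every fibre of $\Bun_P\to\Bun_M$. By [DG2] this condition is stable
under $\DD$. Moreover there is a quasi-compact open $\Omega\subset Y'$ such that
every cuspidal complex or $\mathcal D$-module is both the $!$-extension and the
$*$-extension of its restriction to $\Omega$.

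The next two theorems collect what we need from the geometric Langlands program.

\begin{theorem}[{\rm [GLC], [BD], [FR]}]\label{glc}
Over $\CC$ there is an equivalence
$\LL:\mathcal D\text{\rm -mod}(Y')\to{\rm IndCoh}_{\rm Nilp}({\rm LS})$,
normalized by means of $\kappa$ and a shift, with the following properties.

{\rm (a)} It turns Hecke functors, with any number of legs, into tensor products
with the universal local systems. It matches the components of $Y'$ with the
characters of the band of $\cS$.

{\rm (b)} Its cohomological amplitude is bounded on the right. Direct images
from $\cS$ correspond to cuspidal objects.

{\rm (c)} For stable $\sigma$, the eigensheaf $\cF_\sigma=\LL^{-1}(\sigma_*\CC)$
is a perverse sheaf with nilpotent singular support. It is simple on each
component of $Y'$.

{\rm (d)} Let $\Pf$ be the Pfaffian square root of $\omega_{Y'}$ given by
$\kappa$. Then $\LL$ takes $(\mathcal D\otimes\Pf^{-1})|_{Y'^0}$ to a shifted
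line bundle on a closed substack $\Op$ of ${\rm LS}$. This substack lies in
$\cS$ and is a trivial gerbe over an affine space. The ring $\cO(\Op)$ is the
ring of differential operators on $\Pf|_{Y'^0}$, and the symbols of these
operators are all the homogeneous functions on the Hitchin base $\cH'$ of $C'$.
\end{theorem}

A double cover over $k$ lifts to the Witt vectors of $k$: lift $C$, then the
branch divisor, then its square root $L$. Identify an algebraic closure of the
fraction field with $\CC$. Nearby cycles give a functor $\Psi$ from $\ell$-adic
complexes on $Y'_\CC$ to those on $Y'_k$. It preserves constructibility and
perversity and commutes with $\DD$ (see [HS]). A local system $\sigma$ on $C'_k$
lifts uniquely, and we keep the same letter for the lift. Specialization of
fundamental groups is surjective, so lifting preserves stability, the set
$\Phi(\sigma)$ and admissibility.

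\begin{theorem}[{\rm [GR], [AGK]}]\label{gr}
The functor $\Psi$ commutes with Hecke functors. Let $\sigma$ be a stable local
system on $C'_k$ that is the eigenvalue of a non-zero eigensheaf.

{\rm (a)} The functor $\Psi$ induces an equivalence between the categories of
eigensheaves with eigenvalue $\sigma$ on the two fibres. The perverse sheaf
$\Psi\cF_\sigma$ is cuspidal, and simple on each component.

{\rm (b)} The parameter of a form $f$ as in Theorem 1 is such a local system.
The sheaf $\Psi\cF_\sigma$ then has a Weil structure compatible with its Hecke
property, and $f$ is a multiple of its trace function.
\end{theorem}

According to [OA], the hypothesis of a non-zero eigensheaf always holds. We do
not need this.

\begin{lemma}\label{coh}
Let $\cK$ be a constructible complex on $Y'_\CC$. Then $\LL(\cK)|_\cS$ is
bounded above and has coherent cohomology. For stable $\sigma$,
$$
\RHom(\cK,\cF_\sigma)=(\sigma^*\LL\cK)^\vee,\qquad
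\RHom(\cF_\sigma,\cK)\simeq\sigma^*\LL\cK\,[-2d'] .
$$
\end{lemma}

\pf Enlarge $\Omega$ so that its inclusion $\jmath$ has a functor $\jmath_!$ on
all $\mathcal D$-modules [DG2]. The cone of $\jmath_!\jmath^*\cK\to\cK$ has no
non-zero maps to cuspidal objects, so its transform vanishes on $\cS$. For every
$n$, the complex $\jmath^*\cK$ receives a map from a compact object whose cone
lies in degrees $\leq-n$ [DG1, \S9.4]. The functor $\LL\jmath_!$ preserves
compactness and has amplitude bounded on the right. This proves the first
assertion. The formulas follow by adjunction, since $\sigma$ is a smooth closed
point of ${\rm LS}$. \eop

\begin{lemma}\label{spec}
Let $\sigma$ be as in Theorem \ref{gr} and let $\cK$ be a constructible
$\ell$-adic complex on $Y'_\CC$. Then $\Psi$ induces isomorphisms
$$
\RHom(\cK,\cF_\sigma)\simeq\RHom(\Psi\cK,\Psi\cF_\sigma),\quad
\RHom(\cF_\sigma,\cK)\simeq\RHom(\Psi\cF_\sigma,\Psi\cK).
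$$
\end{lemma}

\pf The forgetful functor from eigensheaves with eigenvalue $\sigma$ to all
sheaves has a left adjoint $\mathsf P$, Beilinson's projector [AGK]. The functor
$\mathsf P$ and its unit are given on both fibres by the same colimit. Each term
of the colimit applies a Hecke functor, tensors with a local system built from
$\sigma$, and integrates over a power of $C'$. These operations commute with
$\Psi$, because $\sigma$ is lisse on the lifted curve and that curve is proper.
So the first map is identified with
$$
\RHom_{\rm eigen}(\mathsf P\cK,\cF_\sigma)\longrightarrow
\RHom_{\rm eigen}(\Psi\mathsf P\cK,\Psi\cF_\sigma),
$$
which is an isomorphism by Theorem \ref{gr}(a). For the second map, apply this to
$\DD\cK$ and to $\DD\cF_\sigma$, an eigensheaf with eigenvalue
$\vartheta(\sigma)$. \eop

\begin{lemma}\label{pure}
In the situation of Theorem 1, each $W_\sigma$ is pure of weight $0$. The Weil
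structure on $\cF=\Psi\cF_\sigma$ can be scaled so that the trace functions of
$\cF$ and $\DD\cF$ are complex conjugate.
\end{lemma}

\pf The geometric monodromy group of $\sigma$ is reductive by stability, hence
semisimple by Grothendieck's theorem. Its centralizer is finite, so it has finite
index in the arithmetic monodromy group. The constituents of $W_\sigma$ therefore
have determinants of finite order, and they are pure of weight $0$ by [La1].

On each component $\cF$ is simple, hence pure, again by [La1]. Hecke functors
preserve weights and link all the components, so the weight is the same
everywhere. Scale it to $0$. The dual of a lisse sheaf of weight $0$ has the
conjugate traces. By Gabber's theorem [Fu], applied on smooth charts through the
rational points, the same holds for intermediate extensions. \eop

\section{Four geometric lemmas}

In the first three lemmas the base field is $\CC$. Let $N$ be the stack of pairs
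$(\cE,\varphi)$ with $\cE\in Y$ and $\varphi\in H^0(C,\g_\cE\otimes D)$. The
decomposition of $\pi_*\omega_{C'}$ shows that
$$
N=\ker\,(i^*T^*Y'\to T^*Y).
$$
The Hitchin map of $C'$ restricts to
$$
h:N\to\cH=\bigoplus_jH^0(C,D^{n_j})\subset\cH',
$$
where the $n_j\geq2$ are the degrees of the basic invariants of $\g$. As
$\sum n_j=\dim B$, Riemann--Roch gives $\dim\cH=a$. The first lemma adapts an
estimate of Chaudouard and Laumon [CL].

\begin{lemma}\label{nilp}
We have $\dim h^{-1}(0)\leq e$.
\end{lemma}

\pf Fix a nilpotent orbit, with Jacobson--Morozov grading $\g=\bigoplus\g_j$ and
parabolic subgroup $P$. Consider the stack of pairs $(\cE_P,\varphi)$, where
$\varphi$ is a section of $(\g_{\geq2})_{\cE_P}\otimes D$ that lies generically
in the open $P$-orbit. The parabolic subgroup of a nilpotent element is
canonical, and a generic reduction to $P$ extends to the whole curve. So, as the
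orbit varies, these stacks cover $h^{-1}(0)$.

Deformations of $(\cE_P,\varphi)$ are governed by the complex
${\rm ad}\,\varphi:(\g_{\geq0})_{\cE_P}\to(\g_{\geq2})_{\cE_P}\otimes D$. Its
cokernel is torsion, so its $\mathbb H^2$ vanishes and the stack is smooth. Let
$\chi_j$ be the Euler characteristic of the bundle attached to $\g_j$. Then
$\sum\chi_j=-d$. By Serre duality, the twist of that bundle by $D$ has Euler
characteristic $-\chi_{-j}+m\dim\g_j$. Hence the dimension of the stack is
$$
d+\chi_{-1}+m\dim\g_{\geq2}.
$$
The map of bundles $\g_{-1}\to\g_1\otimes D$ induced by $\varphi$ is generically
bijective, so $2\chi_{-1}\leq m\dim\g_1$. Finally
$\dim\g_{\geq2}+\frac12\dim\g_1$ is half the dimension of the orbit, which is at
most $\dim G/B$. \eop

\begin{lemma}\label{hitchin}
The equations of $N$ in $i^*T^*Y'$ form, on smooth charts, a regular sequence.
The part $N^0$ of $N$ above $Y^0$ is integral, and $\cO(N^0)=\cO(\cH)$.
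\end{lemma}

\pf By scaling $\varphi$ and by semicontinuity, all fibres of $h$ have dimension
at most $e$. So $\dim N\leq a+e=d'$, which is the expected dimension. Thus $N$ is
a complete intersection and $h$ is flat. The image of each $N^\gamma$ is open,
conical and contains $0$, so it is all of $\cH$.

The bundles $D^{n_j}$ have degree at least $2g$ and are globally generated. By
Bertini's theorem a general point of $\cH$ is transverse to the discriminant. Its
cameral curve is then smooth. It is also connected, since the direct image of its
structure sheaf is an extension of negative powers of $D$ by $\cO_C$. For such a
point the fibre of $h$ is a torsor under a generalized Prym variety [DoG],
[Ng, \S4]. The neutral component of this group is an abelian variety, and its
group of components is a quotient of the Weyl group coinvariants of the
cocharacter lattice. As $G$ is adjoint, these coinvariants have order $|Z|$. The
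fibre meets each of the $|Z|$ stacks $N^\gamma$. So the general fibre of
$N^0\to\cH$ is a torsor under an abelian variety.

By flatness $N^0$ is integral. A function on $N^0$ comes from a rational function
on $\cH$, which is regular by faithful flatness. \eop

\begin{lemma}\label{ampl}
If $\cF$ is perverse with nilpotent singular support, then
$\Ext^j(\cP_!,\cF)=\Ext^j(\cF,\cP_*)=0$ for $j<a$.
\end{lemma}

\pf Let $u:X\to X'$ be a morphism of smooth varieties, $c=\dim X'-\dim X$, and
$\cK$ a perverse sheaf on $X'$. Suppose that the pairs $(x,\xi)$, with
$\xi\in{\rm SS}(\cK)_{u(x)}$ and $u^*\xi=0$, form a set of dimension at most
$n$. We claim that the cohomology sheaves of $u^!\cK$ vanish in degrees $<c-n$.

Factoring $u$ through its graph, we may assume that it is a closed immersion.
Then $u^!\cK$ is the direct image of the microlocalization $\mu_X\cK$ under the
projection of the conormal bundle. The complex $\mu_X\cK[c]$ is perverse and is
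supported on the set above [KS, \S\S4.3, 5.4, 10.3]. So it lies in degrees
$\geq-n$, and the claim follows.

Apply this on smooth charts of $Y'$, using Lemma \ref{nilp}. The relative
dimension of the chart enters both $n$ and the perverse shift, and cancels. We
find that $i^!\cF$ lies in degrees $\geq d'-d-e=a-d$. This gives the first
vanishing. The second follows by applying it to $\DD\cF$. \eop

The morphism $i$ is not proper. The last lemma says that cuspidal sheaves do not
detect this. It uses a twisted form of the Drinfeld--Lafforgue--Vinberg
compactification of the diagonal of $\Bun_G$, for which see [Sch] and [GR].

\begin{lemma}\label{bound}
Let $\cF$ be a cuspidal constructible complex. The functors $\RHom(-,\cF)$ and
$\RHom(\cF,-)$ turn the following natural maps into isomorphisms:
$$
\cP_!\to\cP_*\ \text{ over }\CC,\qquad
\cP_!\to\Psi\cP_!\to\Psi\cP_*\to\cP_*\ \text{ over }k .
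$$
\end{lemma}

\pf {\it Step 1: a compactification.} Let $\overline G$ be the wonderful
compactification of $G$, over $\CC$ or over the Witt vectors. We recall some of
its properties [DS].

-- The affine cone $\widehat G$ for a suitable very ample divisor, supported on
the boundary and stable under inversion, lies in a representation $\mathbb V$ of
$(G\times G)\rtimes\mathbb Z/2$. There is an invariant linear form $s$ with
$G=\widehat G\cap\{s=1\}$.

-- The closure of the maximal torus contains an affine space $\Delta$, with
coordinates $\alpha^{-1}$ for $\alpha$ simple. The action map
$G\times G\times\Delta\to\overline G$ is smooth and surjective.

-- Each boundary orbit fibres over $G/P\times G/P^-$, for a proper standard
parabolic subgroup $P=MU$. The fibre above the base point is fixed pointwise by
$U\times U^-$. It contains the points of the orbit that lie in $\Delta$, and at
these points $\alpha^{-1}=0$ for all roots $\alpha$ of $U$.

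For $\cE\in Y'$, twist $\mathbb V$ by $(\cE,\tau^*\cE)$. The result is a
$\tau$-equivariant vector bundle on $C'$. Let $\overline Y$ classify pairs
$(\cE,\phi)$, where $\phi$ is a non-zero $\tau$-invariant section with values in
$\widehat G$, taken up to a scalar. The projection $\bar\imath:\overline Y\to Y'$
is proper. The function $s(\phi)$ is constant on the curve. Where it is non-zero,
$\phi$ is a lift of $\tau$ to an involution of $\cE$. Such a lift is a descent
datum when it is trivial at the ramification points, an open and closed condition
since $2$ is invertible. We obtain an open immersion $j:Y\to\overline Y$ with
$i=\bar\imath j$.

Up to a shift, the four complexes of the statement are the direct images of
$j_!\Lambda$, $\Psi j_!\Lambda$, $\Psi j_*\Lambda$ and $j_*\Lambda$. Let $\cK$ be
one of these. They agree on $Y$ and vanish on the rest of $\{s\ne0\}$. By Verdier
duality it suffices to prove that, for all cuspidal $\cF$,
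\begin{equation}\label{van}
R\Gamma_c(\{s=0\},\cK\otimes\bar\imath^*\cF)=0 .
\end{equation}
Only the quasi-compact part above $\Omega$ contributes. We write the argument for
connected $C'$. Otherwise one chooses the group $P$ and the point $x$ below on
each component, the two points not being exchanged by $\tau$.
\smallskip

{\it Step 2: strata.} The locus where $\phi$ is generically in the cone over a
given boundary orbit is locally closed. There $\phi$ defines a generic, hence a
global, reduction $\cE_P$ of $\cE$. By $\tau$-invariance, the parabolic reduction
that it defines on $\tau^*\cE$ is $\tau^*\cE_P$.

Under a specialization inside this locus, the graph of the reduction in $\cE/P$
degenerates to the graph of the special reduction plus vertical components. So
its degree, for a relatively ample line bundle, can only drop. If the degree does
not drop, the reduction extends to the family. Fixing the degree therefore gives
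a locally closed stratum, and the stack of the corresponding pairs $(\cE_P,\phi)$
maps to it by a universal homeomorphism.

Now $\phi$ lies in the subbundle fixed by the two unipotent radicals. This
subbundle, and the conditions imposed on $\phi$, depend only on the induced
$M$-bundle. So the stack of pairs maps to a stack of pairs $(\cE_M,\phi)$, and
the fibres $Q$ of this map are fibres of $\Bun_P\to\Bun_M$. By cuspidality and
base change, (\ref{van}) will follow if the cohomology sheaves of $\cK$ are
constant on each $Q$.
\smallskip

{\it Step 3: constancy.} Take a closed point $(\cE_P,\phi)$ of $Q$ and a point
$x\in C^\circ$ with $\phi(x)\neq0$. Lift $x$ to the base ring and choose a
coordinate $t$ at $x$. Let $\widetilde Y$ classify the points of $\overline Y$
with $\phi(x)\neq0$, together with trivializations of $\cE$ and $\tau^*\cE$ on
the formal disc at $x$ in which $\phi$ lies in the cone over $\Delta$. It is the
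limit of the stacks $\widetilde Y_r$ defined with $r$-jets. These are smooth over
$\overline Y$, the transition maps are smooth and surjective, and our point lifts
to some $\tilde y\in\widetilde Y$.

For a root $\alpha$ of $U$, let $\xi_\alpha$ be the root homomorphism, and let
$|\alpha|$ be the sum of the coefficients of $\alpha$ on the simple roots outside
$M$. Fix a large $n$. Let $\mathbb A$ be the affine space of families
$(u_\alpha)$, where $u_\alpha$ is a polar part in $t$ of order at most
$n|\alpha|$. Order the roots by increasing $|\alpha|$. Over
$\mathbb A\times\widetilde Y$, the element
$$
\prod_\alpha\big(\xi_\alpha(u_\alpha),\ \xi_\alpha(\alpha^{-1}(\phi)\,u_\alpha)\big)
$$
of the loop group of $G\times G$ fixes $\phi$. Indeed this is the usual
commutation rule on the torus, and it extends to $\Delta$ by density.

Reglue $\cE$ at $x$ and $\tau x$ by this element. This defines an automorphism of
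$\mathbb A\times\widetilde Y$ that preserves the preimage of $Y$. Its composite
with the projection to $\overline Y$ is formally smooth, and it factors through a
morphism $\rho:\mathbb A\times\widetilde Y_r\to\overline Y$ for large $r$. So
$\rho$ is smooth. The plain projection $\rho_0$ is also smooth, and
$\rho^{-1}(Y)=\rho_0^{-1}(Y)$. Since $j_!$, $j_*$ and $\Psi$ commute with smooth
pullback, we get $\rho^*\cK\simeq\rho_0^*\cK$. In particular $\rho^*\cK$ is
constant on $\mathbb A\times\{\tilde y\}$.

At $\tilde y$ the second factors above are trivial. So $\rho$ restricts to the
map $\mathbb A\to Q$ that reglues $\cE_P$ by $\prod\xi_\alpha(u_\alpha)$. For
large $n$, the graded pieces of $U_{\cE_P}$, with the poles allowed above, have
no $H^1$. Hence this map presents $Q$ as the quotient of $\mathbb A$ by a
connected unipotent group, namely that of the sections of $U_{\cE_P}$ with such
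poles. A sheaf on $Q$ that is constant on $\mathbb A$ is therefore constant.
\eop

\section{Constructing extensions of the parameter}

Let $\mathcal A_W$ be the Satake sheaf of $W$ on the local Hecke stack, and let
${\rm sw}$ be the involution of this stack that exchanges the two bundles. The
fibre functor of the Satake category can be computed from cohomology on the
Hecke stack. It is thus invariant under ${\rm sw}^*$, compatibly with tensor
products and with ${\rm sw}^2=1$.

The resulting involution of $\Gd$ is the pinned duality involution, composed with
the inner automorphism acting by $-1$ on the simple root spaces
[FS, VI.12.1]. This is a Chevalley involution in our sense, and we take it as
$\vartheta$. So ${\rm sw}^*\mathcal A_W=\mathcal A_{W^\vartheta}$.

\begin{proposition}\label{beta}
On $Y'\times C^\circ$ there are isomorphisms
$$
\beta_W:H_W(\cP_!)\longrightarrow\tau^*H_{W^\vartheta}(\cP_!),
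$$
functorial in $W$ and defined over $\Fq$ when the cover is, such that:

{\rm (a)} $\tau^*\beta_{W^\vartheta}\circ\beta_W=1$.

{\rm (b)} For $x_1\neq x_2,\tau x_2$, the map $\beta_{W_1}$ at $x_1$ commutes
with $\beta_{W_2}$ at $x_2$. Their composite extends across $x_1=x_2$ and
restricts there to $\beta_{W_1\otimes W_2}$.

{\rm (c)} If $Z$ acts on $W$ by $\chi$, then $\beta_W$ takes the summand of
index $\gamma$ to that of index $\gamma+\chi$.
\end{proposition}

\pf Let $\mathcal Y$ classify triples $(\cE',x,\phi)$, where $\cE'\in Y'$,
$x\in C^\circ$, and $\phi$ is a descent datum for $\cE'$ on
$C'\setminus\{x,\tau x\}$. The datum $\phi$ identifies the restrictions of $\cE'$
to the punctured discs at $\tau x$ and $x$. This gives a map from $\mathcal Y$ to
the local Hecke stack.

Extend the descended bundle across $\pi(x)$ by the restriction of $\cE'$ to the
disc at $\tau x$. We get a bundle $\cE$ on $C$ such that $\cE'$ is a modification
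of $\pi^*\cE$ at $x$ alone, and this construction is reversible. By base change,
$H_W(\cP_!)$ is the $!$-direct image of $\mathcal A_W[d]$ from $\mathcal Y$ to
$Y'\times C^\circ$.

The involution $(\cE',x,\phi)\mapsto(\cE',\tau x,\phi)$ of $\mathcal Y$ lies over
${\rm sw}$. It defines $\beta_W$ and gives (a). It replaces $\cE$ by its
modification at $\pi(x)$, which gives (c) for the appropriate sign convention in
the indexing. For (b), use the same stack with two points $x_1\neq\tau x_2$ and
the fusion product of the Satake sheaves. The involution that moves both points
is defined everywhere on it. Away from the diagonal it is the product of the two
commuting involutions that move one point each. \eop

Over $\CC$, put $\cM=\LL(\cP_!)|_\cS=\bigoplus_\gamma\cM^\gamma$.

\begin{proposition}\label{supp}
{\rm (a)} The cohomology sheaves of $\cM$ are annihilated by the ideal of
$\cZ^{\rm all}$.

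{\rm (b)} In the situation of Theorem 1, put $\cF=\Psi\cF_\sigma$. Each group
$H^j_c(Y_k,i^*\cF)$ is a module over the ring of functions on the finite set
$\Phi(\sigma)$, compatibly with Frobenius. The non-zero $Z$-eigenfunctions
permute transitively the summands given by the components of $Y$.
\end{proposition}

\pf In case (a), let ${\rm Spec}\,R\to\cS$ be a smooth chart, $\sigma$ the
family that it carries, and $J$ a cohomology module of $\cM$ on the chart. In case
(b), let $R=\Lambda$ and $J=H^j_c(Y_k,i^*\cF)$. In both cases $J$ is a finite
$R$-module. Apply $\LL$ to the maps $\beta$ in case (a); in case (b), tensor them
with $\cF$ and take cohomology with compact support along $Y'$. We obtain
horizontal isomorphisms on $C^\circ$,
$$
J\otimes_RW_\sigma\longrightarrow J\otimes_RW_{\sigma^\dagger},
$$
functorial in $W$.

Their matrix coefficients lie in ${\rm End}_R(J)$. By Proposition \ref{beta}(b)
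they commute at general pairs of points, hence at all pairs. So they generate a
commutative $R$-subalgebra $R'$. Over $R'$ our maps form a tensor isomorphism,
again by \ref{beta}(b). This is an isomorphism
$\psi:\sigma_{R'}\to\sigma_{R'}^\dagger$, and $\psi^\dagger\psi=1$ by
\ref{beta}(a). Being horizontal, $\psi$ extends to $C'$.

In case (a) it follows from Lemma \ref{fixed} that ${\rm Spec}\,R'\to\cS$ factors
through $\cZ^{\rm all}$. The kernel of $R\to R'$ is the annihilator of $J$, which
proves (a).

In case (b), $\psi$ is an $R'$-point of the reduced finite scheme $\Phi(\sigma)$.
This is the module structure. A non-zero eigenfunction on the $Z$-torsor
$\Phi(\sigma)$ is invertible. It is a matrix coefficient of a representation $W$
with a central character, and all characters of $Z$ occur in this way. The last
assertion thus follows from \ref{beta}(c). \eop

\section{Multiplicity one}

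This section proves Theorem 2. The base field is $\CC$.

\begin{lemma}\label{vb}
Each $\cM^\gamma[-a]$ is a vector bundle on $\cZ$. Its rank $r\ge0$ does not
depend on $\gamma$. Moreover $\cM=\LL(\cP_*)|_\cS$.
\end{lemma}

\pf By Lemmas \ref{coh} and \ref{bound}, the map $\cM\to\LL(\cP_*)|_\cS$ is an
isomorphism on all derived fibres. It is an isomorphism by Nakayama's lemma. By
Lemmas \ref{coh} and \ref{ampl}, the fibres of $\cM$ lie in degrees from $a-2d'$
to $-a$. So $\cM[-a]$ is locally a complex of finite free modules in degrees from
$-2e$ to $0$.

By Proposition \ref{supp} and Lemma \ref{fixed}, its cohomology is supported in
codimension at least $2e$. The acyclicity lemma of Peskine and Szpiro shows that
the complex is a resolution of its $H^0$. This module has projective dimension at
most $2e$. By the Auslander--Buchsbaum formula it is Cohen--Macaulay, with
support of pure codimension $2e$, or it is zero. It is therefore a maximal
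Cohen--Macaulay module on the smooth stack $\cZ$, hence locally free.

The rank of $\cM^\gamma$ is constant by Proposition \ref{conn}. It is independent
of $\gamma$ by Proposition \ref{beta}(c). \eop

It remains to show that $\cZ\neq\emptyset$ and $r=1$. For this we follow the
calculation of global differential operators in [BD] and [FT], which corresponds
to the case $C'=C\sqcup C$.

\begin{lemma}\label{pfaff}
We have $i^*\Pf\simeq\omega_Y$.
\end{lemma}

\pf The fibre of $i^*\Pf$ at $\cE$ is the Pfaffian line of
$R\Gamma(C,\g_\cE\otimes\pi_*\kappa)$, for the $\omega_C$-valued form given by
the Killing form and the trace. Let $\pi_*\kappa=\kappa_+\oplus\kappa_-$ be the
decomposition under $\tau$. The squares of $\kappa_+$ and $\kappa_-$ map into the
summand $D$ of $\pi_*\omega_{C'}$, which the trace kills. So the form is
hyperbolic, and the Pfaffian line is $\det R\Gamma(C,\g_\cE\otimes\kappa_+)$. As
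$G$ acts trivially on $\det\g$, this line bundle on $Y$ does not change when a
point is added to the divisor of $\kappa_+$. It is thus isomorphic to
$\det R\Gamma(C,\g_\cE)=\omega_Y$. \eop

\begin{lemma}\label{cyclic}
The $\cO(\Op)$-module $H^0(Y'^0,\Pf\otimes\cP_*^0)$ is cyclic and non-zero.
\end{lemma}

\pf As a complex of $\mathcal D$-modules, $\cP_*$ is the direct image of $\cO_Y$.
On smooth charts, compute it with the Spencer complex, filtered by order. The
graded complex is the Koszul complex of $N\subset i^*T^*Y'$, twisted by
$\omega_Y\otimes i^*\omega_{Y'}^{-1}$. It is a resolution by Lemma \ref{hitchin},
and $i$ is affine. So $\cP_*^0$ is a single $\mathcal D$-module, with a
filtration compatible with changes of chart. By Lemma \ref{pfaff}, the graded
module of $\Pf\otimes\cP_*^0$ is the direct image of $\cO_{N^0}$. The function
$1$ gives a non-zero section $\delta$ of the lowest step.

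Let $v$ be any non-zero global section. It has finite order on each quasi-compact
open substack that meets $i(Y^0)$. Since $N^0$ is integral, this order does not
depend on the open substack. The symbol of $v$ is then a homogeneous function on
$N^0$. By Lemma \ref{hitchin} it comes from $\cH$, so it extends to $\cH'$. By
Theorem \ref{glc}(d) there is $b\in\cO(\Op)$ such that $v-b\delta$ has smaller
order. By induction, $\delta$ is a generator. \eop

\noi{\it Proof of Theorem 2}. The module of Lemma \ref{cyclic} is
${\rm Hom}(\mathcal D\otimes\Pf^{-1},\cP_*^0)$. By Theorem \ref{glc}, it is a
cohomology module of the $!$-restriction of $\cM^0$ to $\Op$, twisted by a line
bundle with the opposite central character. It is non-zero, so
$\cZ\neq\emptyset$ and $r\geq1$.

\'Etale locally, $\cM^0$ is $\cO_\cZ[a]^{\oplus r}$. Hence the module is locally
a sum of $r$ isomorphic modules. But it is cyclic, so its fibre at a point of its
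support has dimension $1$. Thus $r=1$. \eop

\section{Computing the period}

We now prove Theorem 1. Put $\cF=\Psi\cF_\sigma$, normalized as in Lemma
\ref{pure}. We may assume that $f$ is its trace function, so that $\bar f$ is
that of $\DD\cF$. Let $\cF^0$ be the restriction of $\cF$ to $Y'^0$. Over $k$, set
$$
A=\Ext^*(\cF^0,\cF^0),\qquad V=\Ext^*(\cF^0,\cP^0_*),\qquad
V'=\Ext^*(\cP^0_*,\cF^0).
$$
The geometric Frobenius $\Fr$ acts on these spaces and respects Yoneda products.

\begin{proposition}\label{ext}
{\rm (a)} There is a Frobenius-equivariant isomorphism $A\simeq\bigwedge^*T$. The
same holds on every Frobenius-stable component of $Y'$.

{\rm (b)} If $\Phi(\sigma)$ has no admissible element, then
$H^*_c(Y_k,i^*\cF)=0$.

{\rm (c)} Otherwise $V$ and $V'$ are annihilated by $T^+$, and each is free over
$\bigwedge^*T^-$ on one generator of degree $a$. The product
$V'^{\,a}\otimes V^{a+2e}\to A^{2d'}$ is an isomorphism.
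\end{proposition}

\pf By Lemmas \ref{spec} and \ref{bound}, the three spaces and their products are
the same over $k$ and over $\CC$. Likewise $H^*_c(Y_k,i^*\cF)$ is, up to a shift,
dual to $\Ext^*(\cF_\sigma,\cP_*)$ computed over $\CC$. So (b) follows from
Theorem 2.

Over $\CC$, let $R$ be the completed local ring of $S$ at $\sigma$. It is a power
series ring with tangent space $T$, and $A=\Ext^*_R(\CC,\CC)=\bigwedge^*T$. In
case (c), write $R=R^+\hat\otimes R^-$, where $R^\pm$ has tangent space $T^\pm$
and the quotient $R^+$ defines $\cZ$. By Theorem 2 and Lemma \ref{vb},
$$
V=\Ext^*_R(\CC,R^+[a]),\qquad V'=\Ext^*_R(R^+[a],\CC).
$$
Since $\dim T^+=2a$ and $\dim T^-=2e$, the Koszul resolution gives (c).

It remains to check that $A^1\simeq T$ commutes with Frobenius. Take $W=\gd$.
Applying $H_W$ to a class in $A^1$ gives a class in
$$
\Ext^1(\cF^0\boxtimes W_\sigma,\cF^0\boxtimes W_\sigma)=
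\big(A^1\otimes H^0(C',{\rm End}\,W_\sigma)\big)\oplus
H^1(C',{\rm End}\,W_\sigma).
$$
Projection to the second summand defines a map
$A^1\to H^1(C',{\rm End}\,W_\sigma)$. This map commutes with Frobenius and with
$\Psi$. Over $\CC$, by Theorem \ref{glc}(a), it sends a first order deformation
of $\sigma$ to the induced deformation of $W_\sigma$. So it is the map induced by
the split injection ${\rm ad}:\gd\to{\rm End}\,W$. That map is injective and
Frobenius-equivariant, which proves our claim. The argument is the same on the
other components. \eop

\noi{\it Proof of Theorem 1}. We have
$$
\lambda(f)=\sum_{\cE\in Y(\Fq)}\frac{f(\pi^*\cE)}{|{\rm Aut}\,\cE|}
={\rm tr}\big(\Fr,H^*_c(Y_k,i^*\cF)\big),
$$
by the trace formula on the quasi-compact stack $i^{-1}(\Omega)$. Traces on graded
spaces are alternating. Let $\lambda^\gamma(f)$ be the contribution of
$Y^\gamma$.

Suppose that $\sigma$ has no admissible extension to $W_F$. By Lemma \ref{fixed},
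the elements of $\Phi(\sigma)$ are all admissible or none is. If none is, then
$\lambda(f)=0$ by Proposition \ref{ext}(b). Otherwise $\Fr$ has no fixed point on
$\Phi(\sigma)$. By Proposition \ref{supp}(b), each cohomology group is a direct
sum indexed by $\Phi(\sigma)$, and $\Fr$ permutes the summands accordingly. So
again $\lambda(f)=0$.

Now let $\tilde\sigma$ be an admissible extension. Then $\Fr$ acts trivially on
the $Z$-torsor $\Phi(\sigma)$. By Proposition \ref{supp}(b), all the
$\lambda^\gamma(f)$ are equal, so
\begin{equation}\label{e1}
\lambda(f)=|Z|\,\lambda^0(f).
\end{equation}

The spaces $T^+$ and $T^-$ are the cohomology on $C$ of the middle extensions of
$\Ad\circ\tilde\sigma$ and of its twist by $\eta$. Cup product makes them
symplectic, and $\Fr$ is a similitude of ratio $q$. Put
$L^+=L(1,\tilde\sigma,\Ad)$ and $L^-=L(1,\tilde\sigma,\Ad\otimes\eta)$. Then
$$
L^\pm=\det(1-q^{-1}\Fr\mid T^\pm)=\det(1-\Fr^{-1}\mid T^\pm),\qquad
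\det(\Fr\mid T^+)=q^a .
$$
Both $L$-values are non-zero, since $T$ is pure of weight $1$.

The dual of $A$ is $H^*_c(Y'^0_k,\cF\otimes\DD\cF)$. There are $|Z|$
Frobenius-stable components of $Y'$, whether or not $C'_k$ is connected. So
Proposition \ref{ext}(a) gives
\begin{equation}\label{e2}
\|f\|^2=|Z|\,L^+L^- .
\end{equation}

By Verdier duality, and by Lemma \ref{bound} in the case of $V'$,
$$
V^\vee=H^*_c(Y^0_k,i^*\cF)[d](d),\qquad V'^\vee=H^*_c(Y^0_k,i^*\DD\cF)[d].
$$
Let $\mu$ and $\mu'$ be the eigenvalues of $\Fr$ on the lines $V^a$ and
$V'^{\,a}$. Taking traces and using Proposition \ref{ext}(c), we find
$$
\lambda^0(f)=(-1)^{a+d}q^d\mu^{-1}L^-,\qquad
\lambda^0(\bar f)=(-1)^{a+d}\mu'^{-1}L^- .
$$
The same proposition gives $V'^{\,a}\otimes V^a\otimes\det T^-\simeq\det T$.
Hence $\mu\mu'=q^a$, and
\begin{equation}\label{e3}
|\lambda^0(f)|^2=q^{d-a}(L^-)^2=q^{-m\dim B}(L^-)^2\neq0 .
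\end{equation}
The theorem follows from (\ref{e1}), (\ref{e2}) and (\ref{e3}). \eop

\appendix
\section{A connectedness result}

Here we use that $g\geq2$ and that $\Gd$ is simply connected. The method of
counting points is that of Liebeck and Shalev [LS].

\begin{proposition}\label{conn}
The stack $\cZ$ has at most one connected component.
\end{proposition}

\pf Choose standard generators of the fundamental group of $\pi(C^\circ)$. The
admissible homomorphisms to ${}^LX$ form the variety $\mathcal R$ of solutions of
$$
[x_1,y_1]\cdots[x_g,y_g]\,\epsilon_1\cdots\epsilon_{2m}=1 .
$$
Each $x_j$ and $y_j$ lies in a component of ${}^LX$ prescribed by the cover, and
each $\epsilon_j$ lies in the conjugacy class of $\vartheta$. In the classical
topology, the space underlying $\cZ$ is a continuous image of a Zariski open
subset of $\mathcal R$. So it suffices to prove that $\mathcal R$ is irreducible.

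Each component of $\mathcal R$ has dimension at least $(2g-1)\dim G+2m\dim B$.
Geometric irreducibility can be tested modulo large primes. So, by the Lang--Weil
estimate, it is enough to prove the following. Let $\Gamma=\Gd(\mathbb F)$, for a
finite field $\mathbb F$. Then, uniformly in $w\in\Gamma$, the number of
$\mathbb F$-solutions of $\prod[x_j,y_j]=w$ is $|\Gamma|^{2g-1}(1+o(1))$ as
$|\mathbb F|\to\infty$.

Let $\varrho$ be an irreducible representation of $\Gamma$, of degree $n$ and
character $\chi$. We claim that the average of $\varrho([x,y])$, for $x$ and $y$
in given cosets of $\Gamma$, is the scalar $0$ or $n^{-2}$. Since $[x,yx]=[x,y]$
and $[y,x]=[x,y]^{-1}$, we may assume $y\in\Gamma$. Write $x=u\epsilon$, with
$u\in\Gamma$ and $\epsilon\in\{1,\vartheta\}$. The average over $u$ is
$n^{-1}\chi(\epsilon(y))\varrho(y^{-1})$. Its average over $y$ is
$n^{-2}\langle\chi\circ\epsilon,\chi\rangle$, as claimed.

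By Fourier inversion, the number of solutions divided by $|\Gamma|^{2g-1}$
differs from $1$ by at most
$$
\sum_{\chi\neq1}\chi(1)^{2-2g}\leq\sum_{\chi\neq1}\chi(1)^{-2}.
$$
The groups $\Gamma$ are quasisimple of fixed Lie type, for large $\mathbb F$. For
such groups the last sum tends to $0$ by [LS, Theorem 1.1]. \eop

\section*{References}
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

[AGK] D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum,
Y. Varshavsky, {\it The stack of local systems with restricted variation and
geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906
(section numbers refer to this paper); {\it Automorphic functions as the trace of
Frobenius}, arXiv:2102.07906.

[AP] U. K. Anandavardhanan, D. Prasad, {\it On the ${\rm SL}(2)$ period
integral}, Amer. J. Math. 128 (2006).

[BC] P. Broussous, with an appendix by F. Court\`es, {\it Distinction of the
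Steinberg representation}, Int. Math. Res. Not. (2014).

[BD] A. Beilinson, V. Drinfeld, {\it Quantization of Hitchin's integrable system
and Hecke eigensheaves}, preprint.

[BP] R. Beuzart-Plessis, {\it On distinguished square-integrable representations
for Galois pairs and a conjecture of Prasad}, Invent. Math. 214 (2018).

[BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, {\it Relative Langlands
duality}, arXiv:2409.04677.

[CL] P.-H. Chaudouard, G. Laumon, {\it Un th\'eor\`eme du support pour la
fibration de Hitchin}, Ann. Inst. Fourier 66 (2016).

[CW] K. Chen, Z. Wang, {\it Gross--Prasad conjecture in geometric Langlands},
arXiv:2610.36377.

[DG1] V. Drinfeld, D. Gaitsgory, {\it On some finiteness questions for algebraic
stacks}, Geom. Funct. Anal. 23 (2013).

[DG2] V. Drinfeld, D. Gaitsgory, {\it Geometric constant term functor(s)},
Selecta Math. 22 (2016); {\it Compact generation of the category of D-modules on
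the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015).

[DoG] R. Donagi, D. Gaitsgory, {\it The gerbe of Higgs bundles}, Transform.
Groups 7 (2002).

[DS] C. De Concini, T. A. Springer, {\it Compactification of symmetric
varieties}, Transform. Groups 4 (1999).

[Fl] Y. Flicker, {\it Twisted tensors and Euler products}, Bull. Soc. Math.
France 116 (1988).

[FLO] B. Feigon, E. Lapid, O. Offen, {\it On representations distinguished by
unitary groups}, Publ. Math. IH\'ES 115 (2012).

[FR] J. F\ae rgeman, S. Raskin, {\it Non-vanishing of geometric Whittaker
coefficients for reductive groups}, arXiv:2207.02955.

[FS] L. Fargues, P. Scholze, {\it Geometrization of the local Langlands
correspondence}, arXiv:2102.13459.

[FT] E. Frenkel, C. Teleman, {\it Geometric Langlands correspondence near opers},
arXiv:1306.0876.

[Fu] K. Fujiwara, {\it Independence of $\ell$ for intersection cohomology (after
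Gabber)}, Adv. Stud. Pure Math. 36 (2002).

[GLC] D. Gaitsgory, S. Raskin et al., {\it Proof of the geometric Langlands
conjecture I--V}, arXiv:2405.03599 and its sequels.

[GR] D. Gaitsgory, S. Raskin, {\it Geometric Langlands in positive characteristic
from characteristic zero}, arXiv:2508.02237.

[HS] D. Hansen, P. Scholze, {\it Relative perversity}, Comm. Amer. Math. Soc. 3
(2023).

[J] H. Jacquet, {\it Kloosterman identities over a quadratic extension II}, Ann.
Sci. \'Ecole Norm. Sup. 38 (2005).

[KS] M. Kashiwara, P. Schapira, {\it Sheaves on manifolds}, Springer, 1990.

[La1] L. Lafforgue, {\it Chtoucas de Drinfeld et correspondance de Langlands},
Invent. Math. 147 (2002).

[La2] V. Lafforgue, {\it Chtoucas pour les groupes r\'eductifs et
param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

[LS] M. Liebeck, A. Shalev, {\it Character degrees and random walks in finite
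groups of Lie type}, Proc. London Math. Soc. 90 (2005).

[LW] S. Liu, Z. Wang, {\it Higher period integrals and derivatives of
$L$-functions}, arXiv:2504.00275.

[Ng] B. C. Ng\^o, {\it Le lemme fondamental pour les alg\`ebres de Lie}, Publ.
Math. IH\'ES 111 (2010).

[OA] OpenAI, {\it The restricted geometric Langlands equivalence in positive
characteristic}, preprint (2026), github.com/openai/math.

[Pr] D. Prasad, {\it A `relative' local Langlands correspondence},
arXiv:1512.04347.

[Sch] S. Schieder, {\it Geometric Bernstein asymptotics and the
Drinfeld--Lafforgue--Vinberg degeneration for arbitrary reductive groups},
arXiv:1607.00586.

[SV] Y. Sakellaridis, A. Venkatesh, {\it Periods and harmonic analysis on
spherical varieties}, Ast\'erisque 396 (2017).

\end{document}
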